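\documentclass[11pt]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\bl}{{\bm\lambda}}
\newcommand{\bmu}{{\bm\mu}}
\newcommand{\bn}{{\bm\nu}}
\newcommand{\br}{{\bm\rho}}
\newcommand{\bt}{{\bm\tau}}
\newcommand{\bk}{{\bm\kappa}}

\begin{document}
\title{The threshold for equidistribution of tensor products\\ of representations of $\GL_n(\F_q)$ and $\GU_n(\F_q)$}
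\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be $\GL_n(\F_q)$ or $\GU_n(\F_q)$, with centre $Z$. For split semisimple characters of $\GL_n(\F_q)$, Hausel, Letellier, Rodriguez-Villegas and Scognamiglio expressed the multiplicity $\langle\chi_1\otimes\cdots\otimes\chi_k,1\rangle$ through Kac polynomials of a star-shaped quiver. The fundamental region of this quiver is given by $\delta\geq0$, where $\delta=\sum_i r(\chi_i)-2n$ and $r(\chi)$ is the rank of $\chi$.

We show that $\delta$ controls the size of the multiplicity for \emph{arbitrary} irreducible characters of both groups, uniformly in $n$, $q$ and $k$. There is an absolute constant $C$ such that, if $n,\delta\geq C$ and the product of the central characters is trivial, then
\[
\langle\chi_1\otimes\cdots\otimes\chi_k,1\rangle=\frac{\chi_1(1)\cdots\chi_k(1)}{|G/Z|}\,(1+E),\qquad |E|\leq q^{\,C-\delta(1-C/n)} .
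\]
The threshold $2n$ and the error term are optimal up to the value of $C$: for fixed $\delta$ we exhibit families in which $1+E$ tends to a partial theta function. The proof rests on a bound for all character ratios of $G$ in terms of the rank of the character and the dimension of the conjugacy class, with best possible leading exponent. As consequences we obtain a non-vanishing criterion, and cutoff with bounded window for the tensor product Markov chain of every non-linear irreducible character of rank $o(n)$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines how large a tensor product of irreducible representations of a finite general linear or unitary group must be to guarantee that it decomposes like the regular representation.

\subsection{Review on multiplicities}

Let $G=G_n$ be $\GL_n(\F_q)$ or $\GU_n(\F_q)$, and put $\epsilon=1$ or $\epsilon=-1$ accordingly. The centre $Z$ has order $q-\epsilon$. We call a tuple $(\chi_1,\dots,\chi_k)$ of irreducible characters \emph{balanced} if the product of its central characters is trivial. The multiplicity $\langle\chi_1\otimes\cdots\otimes\chi_k,1\rangle$ vanishes for all other tuples. For a balanced tuple we set
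\begin{equation}\label{eq:frob}
\mathcal M(\chi_1,\dots,\chi_k):=\frac{|G/Z|}{\prod_i\chi_i(1)}\,\langle\chi_1\otimes\cdots\otimes\chi_k,1\rangle=\sum_{g\in G/Z}\ \prod_{i=1}^k\frac{\chi_i(g)}{\chi_i(1)} .
\end{equation}
The identity contributes $1$, so the question is when $\mathcal M$ is close to $1$.

One line of work gives exact formulae for $\GL_n(\F_q)$. Generic tuples were treated by Hausel, Letellier, Rodriguez-Villegas \cite{HLRV} and Letellier \cite{Le1}, unipotent tuples by Letellier \cite{Le2}, and all split semisimple tuples by Scognamiglio \cite{Sc}. The answers are polynomials in $q$ attached to a star-shaped quiver. Their leading terms give the size of the multiplicity when $n$ is fixed and $q\to\infty$, but not when $q$ is fixed and $n\to\infty$.

A second line of work estimates the sum (\ref{eq:frob}), following the method of Diaconis and Shahshahani \cite{DS}. Guralnick, Larsen, Tiep \cite{GLT} and Gurevich, Howe \cite{GH} related character ratios to the level, or tensor rank, of a character. Bezrukavnikov, Liebeck, Shalev, Tiep \cite{BLST} found optimal exponents at many elements, with a multiplicative constant that depends on $n$. Larsen and Tiep \cite{LT} proved that
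\begin{equation}\label{eq:LT}
|\chi(g)|\leq\chi(1)^{1-c\log|g^H|/\log|H|}
\end{equation}
for all quasisimple groups $H$ of Lie type, with a small absolute constant $c$. They deduced covering and mixing theorems for tensor products which are optimal up to a constant factor; see also \cite{LST}. Exact mixing times were found for powers of Weil representations by Fulman \cite{Fu} and Fulman, Larsen, Tiep \cite{FLT}. For symmetric groups, Slonim \cite{Sl} recently obtained an asymptotic formula for Kronecker coefficients of characters of nearly maximal degree.

\subsection{Rank of a character and support of an element}

An irreducible character $\chi$ of $G$ is labelled by a family of partitions $\bl=(\lambda(\varphi))$, indexed by Frobenius orbits $\varphi$ of multiplicative characters, with $\sum_\varphi d(\varphi)|\lambda(\varphi)|=n$. Here $d(\varphi)$ is the size of the orbit (see \S\ref{ss:char}). In our convention the trivial character has label $(n)$ and the Steinberg character has label $(1^n)$.

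\begin{definition}
The \emph{rank} of $\chi$ is $r(\chi)=n-\max_\varphi\lambda_1(\varphi)$.
\end{definition}

If $r(\chi)<n/2$, this is the level of \cite{GLT}. Dually, the \emph{support} $s(g)$ of $g\in G$ is the codimension of a largest eigenspace of $g$ over $\overline{\F}_q$. We write $D(g)$ for the dimension of the conjugacy class of $g$ in $\GL_n(\overline{\F}_q)$.

\subsection{Equidistribution of tensor products}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $(\chi_1,\dots,\chi_k)$ be a balanced tuple of irreducible characters of $G$, and put $\delta=\sum_i r(\chi_i)-2n$. If $n\geq C$ and $\delta\geq C$, then
\[
|\mathcal M(\chi_1,\dots,\chi_k)-1|\leq q^{\,C-\delta(1-C/n)} .
\]
\end{theorem}

There is no genericity hypothesis, and $q$ and $k$ are arbitrary. For example, three characters of rank at least $2n/3+d$ with $d\to\infty$ have the expected multiplicity asymptotically, even over $\F_2$.

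\begin{remark}
Suppose that the $\chi_i$ are split semisimple characters of $\GL_n(\F_q)$, with blocks listed by decreasing size. Let $(Q,\alpha)$ be the associated quiver and dimension vector, with central vertex $0$. Then $\delta=-(\alpha,e_0)$, and $\delta\geq0$ says that $\alpha$ lies in the fundamental region. If the tuple is of level $V$ in the sense of \cite{Sc}, the multiplicity is the number $M_{Q,\alpha,V}(q)$ introduced there. Theorem \ref{thm:main} evaluates this number up to a small relative error, with a main term independent of $V$.
\end{remark}

The next result describes the transition at bounded $\delta$. It shows that neither the threshold $2n$ nor the error term can be improved, apart from the value of $C$.

\begin{theorem}\label{thm:window}
Fix $q$, $\epsilon$, $k$, $c>0$ and $\delta\in\mathbb Z$. Let $\chi_1,\dots,\chi_k$ be unipotent characters of $G_n$ with $\sum_i r(\chi_i)=2n+\delta$, whose partitions all satisfy $\lambda_1\geq cn$ and $\lambda_2\leq\lambda_1/4$. Then, as $n\to\infty$,
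\[
\mathcal M(\chi_1,\dots,\chi_k)\longrightarrow\sum_{s\geq0}q^{-s^2}(\epsilon q)^{-\delta s}.
\]
\end{theorem}

We deduce Theorem \ref{thm:main} from a bound on individual character values.

\begin{theorem}\label{thm:bound}
There is an absolute constant $C$ such that, for every irreducible character $\chi$ of $G$ and every $g\in G$,
\[
\frac{|\chi(g)|}{\chi(1)}\leq q^{-\frac{r(\chi)}{2n}\,(D(g)-Cs(g))} .
\]
\end{theorem}

Since $D(g)\geq ns(g)$, the exponent is $-\frac{r(\chi)}{2n}D(g)(1-O(1/n))$. In these terms (\ref{eq:LT}) corresponds to the exponent $-c'r(\chi)D(g)/n$ with a small constant $c'$. Our constant $1/2$ is best possible. It is attained asymptotically by the Steinberg character at all non-central semisimple elements, where the ratio is $q^{-D(g)/2}$, and by the characters of Proposition \ref{prop:gap} at elements of bounded support.

In \S\ref{ss:main} we derive two consequences. Corollary \ref{cor:nonvan} is a non-vanishing criterion. Corollary \ref{cor:cutoff} shows that a tensor product becomes close to Plancherel measure when the sum of the ranks passes $n$.

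\begin{remark}
The difficulty in Theorem \ref{thm:bound} is to lose only a factor $q^{O(s(g))}$, although the usual formulae for $\chi(g)$ have many more terms than that. We treat the largest eigenspace of $g$ with the $q$-analogue of Naruse's hook formula due to Morales, Pak, Panova \cite{MPP}. Naruse's formula was used to bound characters of symmetric groups in \cite{OTT}. The other large pieces of $g$ are treated with the Jacobi--Trudi identity, and the small ones by orthogonality. The exponents are then compared by a Cauchy--Schwarz argument, of the kind used in \cite{HLRV} to find leading terms in the fundamental region. Its remainder term pays for the number of summands.
\end{remark}

\subsection{Final questions}

\subsubsection{Small values of $\delta$}
Our constants are effective, but we have not computed them. We do not decide which multiplicities vanish when $\delta<C$.

\subsubsection{Other groups}
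The proof uses the description of the character table by symmetric functions. It does not cover symplectic or orthogonal groups, nor those characters of $\mathrm{SL}_n$ and $\mathrm{SU}_n$ which do not extend to $G$.

\section{Preliminaries}

From now on $C$ denotes a positive absolute constant, which may change from line to line. Constants implied by $O(\cdot)$ are absolute as well.

\subsection{Symmetric functions}

We follow \cite{Mac}, except that \emph{all labels are transposed}. Thus we put
\[
\sigma_{\lambda/\rho}:=s_{\lambda'/\rho'}=\det(e_{\lambda_i-\rho_j-i+j}),
\]
and we write $P_\mu,Q_\mu$ for the Hall--Littlewood functions $P_{\mu'}(X;x),Q_{\mu'}(X;x)$ of \cite[Ch.~III]{Mac}. The parameter $x$ is real, with $0<|x|\leq1/2$. We have
\[
Q_\mu=b_\mu P_\mu,\qquad b_\mu=\prod_j(x;x)_{\mu_j-\mu_{j+1}},\qquad \tfrac14\leq(x;x)_k:=\prod_{i=1}^k(1-x^i)\leq3 .
\]
We denote the Hall scalar product by $(\,,)$. The bases $P_\mu$ and $Q_\mu$ are dual for the positive definite product $\langle\,,\rangle_x$ in which the power sums are orthogonal and $\langle p_\rho,p_\rho\rangle_x=z_\rho\prod_i(1-x^{\rho_i})^{-1}$. The Pieri rule \cite[III (3.2)]{Mac} reads
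\begin{equation}\label{eq:pieri}
e_kP_\kappa=\sum_\mu\ \prod_j\genfrac[]{0pt}{}{\mu_j-\mu_{j+1}}{\mu_j-\kappa_j}_x P_\mu ,
\end{equation}
where $|\mu|=|\kappa|+k$ and $\mu_1\geq\kappa_1\geq\mu_2\geq\kappa_2\geq\cdots$. Each Gaussian binomial here is bounded by an absolute constant.

\begin{lemma}\label{lem:JT}
Let $\rho\subseteq\lambda$ and $a=|\lambda|-|\rho|$.

\noindent(1) The function $\sigma_{\lambda/\rho}$ is a signed sum of at most $4^a$ products $\prod_ie_{k_i}$, each with $\sum_ik_i^2\geq\sum_i(\lambda_i-\rho_i)^2$.

\noindent(2) The sum of the Schur coefficients of $\sigma_{\lambda/\rho}$ is at most $4^{|\lambda|}$, and also at most $8^{|\lambda|-\lambda_1}$.
\end{lemma}

\begin{proof}
(1) The term of a permutation $\pi$ has $k_i=(\lambda_i-i)-(\rho_{\pi(i)}-\pi(i))$. The stated inequality is the rearrangement inequality. The sequence $(k_i)$ determines $\pi$. Suppose that the term is non-zero and $\lambda_i=\rho_i$. Then $\pi(i')\geq i$ for $i'\geq i$, and $\pi(i')>i$ for $i'>i$. So $\pi(i)=i$ and $k_i=0$. Hence non-zero terms inject into the weak compositions of $a$ on a fixed set of at most $a$ indices.

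(2) Comparing degrees in induction and in restriction of characters of symmetric groups gives $(c^\lambda_{\rho\tau})^2\leq\binom{|\lambda|}{|\rho|}$. This proves the first bound. Let a bar denote removal of the first part. By the Littlewood--Richardson rule, $e_{\lambda_1-\rho_1}\sigma_{\bar\lambda/\bar\rho}-\sigma_{\lambda/\rho}$ is Schur positive. As $e_k\sigma_\tau$ is a sum of at most $2^{|\tau|}$ Schur functions, the second bound follows from the first.
\end{proof}

\begin{lemma}\label{lem:schur}
We have $Q_\mu=\sum_{\nu\trianglerighteq\mu}c_\nu\sigma_\nu$ with $\sum_\nu|c_\nu|\leq C^{|\mu|-\mu_1+1}$.
\end{lemma}

\begin{proof}
Triangularity for the dominance order is standard. Put $s=|\mu|-\mu_1$. There are at most $2^{s+1}$ partitions $\nu\trianglerighteq\mu$, and each has $|\nu|-\nu_1\leq s$. In plethystic notation, $c_\nu=\langle Q_\mu,\sigma_\nu[(1-x)X]\rangle_x$. The Cauchy--Schwarz inequality gives
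\[
c_\nu^2\leq b_\mu\,\big(\sigma_\nu,\sigma_\nu[(1-x)X]\big)=b_\mu\sum_\tau(-x)^{|\tau|}(\sigma_{\nu/\tau},\sigma_{\nu/\tau'}).
\]
If both $\tau$ and $\tau'$ are contained in $\nu$, then $|\tau|-\tau_1\leq s$ and $\tau_1\leq s+1$. So at most $2^{2s+2}$ terms are non-zero. Each has modulus at most $64^s$ by Lemma \ref{lem:JT}(2). Finally $b_\mu\leq3^{s+1}$.
\end{proof}

We now recall the hook formula of Morales, Pak, Panova \cite[Theorem 1.4]{MPP}. With our transposed labels, let $[\lambda]=\{(i,j):1\leq i\leq\lambda_j\}$, and let $h(i,j)$ be the hook length. Then
\begin{equation}\label{eq:MPP}
\sigma_{\lambda/\rho}(1,x,x^2,\dots)=\sum_{U}\ \prod_{(i,j)\in[\lambda]\setminus U}\frac{x^{\lambda_j-i}}{1-x^{h(i,j)}},
\end{equation}
where $U$ runs over the excited diagrams of $[\rho]$ in $[\lambda]$. We need only two facts about these subsets of $[\lambda]$. One of them is $[\rho]$. Each of them is obtained by moving every cell $(i,j)\in[\rho]$ to a cell $(i+e,j+e)$, where $e\geq0$ depends on the cell.

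\begin{lemma}\label{lem:naruse}
For $\rho\subseteq\lambda$, define $H$ by
\[
\frac{\sigma_{\lambda/\rho}(1,x,x^2,\dots)}{\sigma_{\lambda}(1,x,x^2,\dots)}=H\,x^{-\sum_j(\lambda_j\rho_j-\rho_j(\rho_j+1)/2)} .
\]
Then $|H|\leq3^{|\rho|}$. If $\rho=(s)$ and $\lambda_1-\lambda_2\geq w\geq s$, then $|H-1|\leq5^s|x|^{w-s}$.
\end{lemma}

\begin{proof}
By (\ref{eq:MPP}) the quotient is $\sum_U\prod_{(i,j)\in U}(1-x^{h(i,j)})x^{i-\lambda_j}$. The power of $x$ for $U=[\rho]$ is the one displayed. Moving $(i,j)$ by $e$ steps multiplies this power by $x^{\lambda_j-\lambda_{j+e}+e}$. Hence $|H|\leq\big(\frac{1+|x|}{1-|x|}\big)^{|\rho|}$.

In the second case, the diagrams $U\neq[\rho]$ contribute at most $3^s|x|^w$ to $|H|$. The diagram $[\rho]$ contributes $\prod_{i\leq s}(1-x^{h(i,1)})$, where $h(i,1)\geq w-s$.
\end{proof}

\subsection{The character table}\label{ss:char}

Put $t=(\epsilon q)^{-1}$. Let $F$ be the map $z\mapsto z^{\epsilon q}$ on $\overline{\F}_q^{\,*}$, and let $M_k$ be the group of fixed points of $F^k$. For $d\mid k$ we regard characters of $M_d$ as characters of $M_k$, through the norm $z\mapsto\prod_{0\leq i<k/d}F^{id}(z)$. Let $\Phi$ be the set of $F$-orbits in $\overline{\F}_q^{\,*}$, and $\Theta$ the set of $F$-orbits in the direct limit of the character groups. We write $d(\cdot)$ for the size of an orbit, and $1$ for the orbit $\{1\}\in\Phi$.

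A \emph{multipartition} $\bl$ is a finitely supported function from $\Theta$ or $\Phi$ to partitions. We put
\[
\|\bl\|=\sum_{\varphi,i}d(\varphi)\lambda_i(\varphi),\qquad N(\bl)=\sum_{\varphi,i}d(\varphi)\lambda_i(\varphi)^2 .
\]

\begin{remark}\label{rem:count}
Give a pair $(\varphi,k)$ with $k\geq1$ the weight $d(\varphi)k$. There are at most $q^e+1$ pairs of weight $e$. So if each pair also carries one of $K$ colours, there are at most $(4Kq)^u$ multisets of coloured pairs of total weight $u$. In particular there are at most $(4q)^u$ multipartitions of size $u$.
\end{remark}

The conjugacy classes of $G_n$ have representatives $g_\bmu$ indexed by multipartitions on $\Phi$ of size $n$. Here $\mu(f)$ is the transpose of the Jordan type at an eigenvalue in $f$. Thus $s=s(g_\bmu)$ is $n$ minus the largest part of $\bmu$, and $D=D(g_\bmu)$ is $n^2-N(\bmu)$. It follows that
\begin{equation}\label{eq:D}
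\max\big(ns,\,2s(n-s)\big)\leq D\leq2ns-s^2 .
\end{equation}
If $s<n/2$, the largest part belongs to an orbit of size one. Multiplying $g$ by a unique element of $Z$, we can then arrange that $\mu_1(1)=n-s$. We call $\bmu$ \emph{normalized} if this holds or if $s\geq n/2$.

Let $\Lambda$ be the ring of complex symmetric functions in alphabets $X_f$, $f\in\Phi$. We use the parameter $x=t^{d(f)}$ on $X_f$. Let $P_\bmu$, $Q_\bmu$, $\sigma_\bmu$ and $b_\bmu$ be the products over $f$ of the objects defined above, and let $\langle\,,\rangle$ be the bilinear product of the forms $\langle\,,\rangle_{t^{d(f)}}$. The centralizer of $g_\bmu$ has order $q^{N(\bmu)}b_\bmu$. Since $\bmu$ has at most $s+1$ parts,
\begin{equation}\label{eq:b}
4^{-s-1}\leq b_\bmu\leq3^{s+1}.
\end{equation}

For $\varphi\in\Theta$ of size $d$ and $\xi\in\varphi$, define an alphabet $Y_\varphi$ by
\begin{equation}\label{eq:Y}
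p_k(Y_\varphi)=(-1)^{kd-1}\sum_{z\in M_{kd}}\xi(z)\,p_{kd/d(f_z)}(X_{f_z}),
\end{equation}
where $f_z$ is the orbit of $z$. Put $S_{\bl/\br}=\prod_\varphi\sigma_{\lambda(\varphi)/\rho(\varphi)}(Y_\varphi)$. The following theorem is due to Green for $\epsilon=1$, see \cite[Ch.~IV]{Mac}. For $\epsilon=-1$ it is Ennola duality, in the form given by Thiem and Vinroot \cite{TV}.

\begin{theorem}\label{thm:green}
The irreducible characters $\chi^\bl$ of $G_n$ are indexed by the multipartitions on $\Theta$ of size $n$. With a sign depending only on $\bl$,
\[
S_\bl=\pm\sum_{\|\bmu\|=n}\chi^\bl(g_\bmu)\,t^{(N(\bmu)-n)/2}P_\bmu .
\]
\end{theorem}

The coproduct adjoint to multiplication makes every $p_k(X_f)$ primitive, hence also every $p_k(Y_\varphi)$. Therefore
\begin{equation}\label{eq:cop}
\langle S_\bl,AA'\rangle=\sum_\br\langle S_{\bl/\br},A\rangle\langle S_\br,A'\rangle\qquad(A,A'\in\Lambda).
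\end{equation}
For $f\in\Phi$, the functional $E_f=\sum_k\langle\,\cdot\,,e_k(X_f)\rangle$ is a ring homomorphism $\Lambda\to\C$. It sends $p_k(X_f)$ to $(-1)^{k-1}/(1-t^{kd(f)})$ and kills the other alphabets. By (\ref{eq:Y}), the map $E_1$ is the specialization $Y_\varphi=(1,t^{d(\varphi)},t^{2d(\varphi)},\dots)$.

The identity element has $Q_\bmu=(t;t)_ne_n(X_1)$. So Theorem \ref{thm:green} and (\ref{eq:MPP}) give
\begin{align}
\frac{\chi^\bl(g_\bmu)}{\chi^\bl(1)}&=\frac{t^{D/2}}{(t;t)_n}\cdot\frac{\langle S_\bl,Q_\bmu\rangle}{E_1(S_\bl)},\label{eq:ratio}\\
\chi^\bl(1)&=q^{(n^2-N(\bl))/2}\,(t;t)_n\prod_\varphi\prod_{v\in[\lambda(\varphi)]}\big(1-t^{d(\varphi)h(v)}\big)^{-1}.\label{eq:deg}
\end{align}
We will use the following remark on (\ref{eq:deg}). The cells of the first part of a partition have distinct hook lengths, and deleting them does not change the other hook lengths.

\section{Character ratios}

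\subsection{Specializations of skew functions}

\begin{lemma}\label{lem:spec}
Let $\br\subseteq\bl$, and put $A=\sum_{\varphi,i}d(\varphi)\big(\lambda_i(\varphi)-\rho_i(\varphi)\big)^2$.

\noindent(1) $|E_1(S_{\bl/\br})/E_1(S_\bl)|\leq q^{C\|\br\|+(N(\bl)-A)/2}$.

\noindent(2) $|E_f(S_{\bl/\br})|\leq q^{C(\|\bl\|-\|\br\|)-A/(2d(f))}$ for all $f\in\Phi$.

\noindent(3) $|\langle S_\br,\sigma_\bt\rangle|\leq q^{\|\br\|}$ for all multipartitions $\bt$ on $\Phi$.
\end{lemma}

\begin{proof}
(1) Apply Lemma \ref{lem:naruse} to each $\varphi$.

(2) Let $d=d(\varphi)$, $c=\gcd(d,d(f))$, $a=d(f)/c$ and $L=da$. By (\ref{eq:Y}), $E_f(p_k(Y_\varphi))$ vanishes unless $k=al$ for an integer $l$. For $z\in f\subseteq M_L$, the value at $z$ of $\xi$ as a character of $M_{Ll}$ is the $l$-th power of its value as a character of $M_L$. This value is unchanged when $z$ is replaced by $F^c(z)$. Hence there are roots of unity $\zeta_1,\dots,\zeta_c$ such that
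\[
E_f(p_{al}(Y_\varphi))=a\,\frac{\zeta_1^l+\dots+\zeta_c^l}{1-t^{Ll}}\qquad(l\geq1).
\]
It follows that
\[
\sum_kE_f(e_k(Y_\varphi))(-T)^k=\prod_{i=1}^c\prod_{j\geq0}(1-\zeta_it^{Lj}T^a).
\]
We expand each of the $c$ infinite products by Euler's identity. For $k=al$ this gives
\[
|E_f(e_k(Y_\varphi))|\leq\sum_{l_1+\dots+l_c=l}2^l\,q^{-L\sum_i\binom{l_i}2}\leq(2c)^lq^{Ll/2-Ll^2/(2c)}\leq q^{2dk-dk^2/(2d(f))}.
\]
Now apply Lemma \ref{lem:JT}(1) to each $\varphi$.

(3) We may assume that $\|\bt\|=\|\br\|=u$. By Theorem \ref{thm:green} and the orthogonality of characters, $S_\br$ has squared norm $q^u$ for the Hermitian form associated with $\langle\,,\rangle$. Expanding in power sums shows that $\langle\sigma_\bt,\sigma_\bt\rangle\leq2^u$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Expansion of a conjugacy class}

\begin{lemma}\label{lem:expand}
Let $\bmu$ be normalized, of size $n$ and support $s\geq1$, and let $1\leq m\leq n$. Then $Q_\bmu$ is a linear combination of products
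\[
\Pi=e_{\gamma_0}(X_{f_0})\,e_{\gamma_1}(X_{f_1})\cdots e_{\gamma_J}(X_{f_J})\,\sigma_\bt ,
\]
with coefficients whose moduli have sum at most $C^s$, and where
\[
f_0=1,\qquad n-\gamma_0\leq2s,\qquad J\leq\frac{2sm}n,\qquad\Gamma:=\sum_{j=0}^Jd(f_j)\gamma_j^2\geq N(\bmu)-\frac{2sn}m .
\]
\end{lemma}

\begin{proof}
We have $\sum_f(|\mu(f)|-\mu_1(f)+1)\leq s+1$, where $f$ runs over the orbits with $\mu(f)\neq\emptyset$. By Lemma \ref{lem:schur}, it is therefore enough to expand $\sigma_\bn$ when $\nu(f)\trianglerighteq\mu(f)$ for all $f$. For such $\bn$ we have $N(\bn)\geq N(\bmu)$.

If $s<n/2$, call the part $\nu_1(1)\geq n-s$ \emph{special}. If $s\geq n/2$, no part is special. In both cases the non-special parts have total weight at most $2s$. Call a part \emph{long} if it is special or at least $n/m$. At most $2sm/n$ long parts are non-special. The parts which are not long contribute at most $2sn/m$ to $N(\bn)$.

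Fix $f$ and write $\nu=\nu(f)$. Let $\nu_1,\dots,\nu_l$ be its long parts, and let $\nu^\circ$ consist of the others. We expand the Jacobi--Trudi determinant along its first $l$ rows. This writes $\sigma_\nu$ as a signed sum of terms
\[
e_{\gamma_1}\cdots e_{\gamma_l}\,\sigma_{\nu^\circ/\tau},\qquad\gamma_j=\nu_j-j+\pi(j),
\]
indexed by injective maps $\pi$ from $\{1,\dots,l\}$ to the set of columns.

Suppose $l\geq1$. A non-zero term is determined by $(\gamma_1-\nu_1,\gamma_2,\dots,\gamma_l)$. This is a sequence of at most $|\nu|-\nu_1+1$ non-negative integers with sum at most $|\nu|-\nu_1$. So there are at most $4^{|\nu|-\nu_1+1}$ terms. Every initial partial sum of the $\gamma_j-\nu_j$ is non-negative, and summation by parts gives
\[
\sum_{j\leq l}(\gamma_j^2-\nu_j^2)\geq2\sum_{j\leq l}\nu_j(\gamma_j-\nu_j)\geq0 .
\]
Finally, $\sigma_{\nu^\circ/\tau}$ is a sum of at most $4^{|\nu^\circ|}$ Schur functions by Lemma \ref{lem:JT}(2).

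We multiply these expansions over all $f$. We give the index $0$ to the factor coming from the special part. If there is no special part we put $\gamma_0=0$.
\end{proof}

\subsection{The main estimate}

Fix $\chi=\chi^\bl$ of rank $r$, and let $m=n-r$ be its largest part. Call a part of $\bl$ \emph{small} if it is at most $m/4$, and \emph{big} otherwise. Let $B=\sum d(\varphi)\lambda_i(\varphi)$, the sum being over the small parts.

\begin{prop}\label{prop:main}
For all $g\in G$, with $s=s(g)$ and $D=D(g)$,
\[
\frac{|\chi(g)|}{\chi(1)}\leq q^{-\frac{rD}{2n}+Cs-\frac{mBs^2}{64n^2}} .
\]
\end{prop}

\begin{proof}
We may assume that $s\geq1$ and that $g=g_\bmu$ with $\bmu$ normalized. By (\ref{eq:ratio}), it suffices to prove for each product $\Pi$ of Lemma \ref{lem:expand} that
\begin{equation}\label{eq:goal}
\left|\frac{\langle S_\bl,\Pi\rangle}{E_1(S_\bl)}\right|\leq q^{\frac{mD}{2n}+Cs-\frac{mBs^2}{64n^2}} .
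\end{equation}

\emph{Step 1: a sum over chains.} By (\ref{eq:cop}),
\[
\langle S_\bl,\Pi\rangle=\sum\ \langle S_{\br^J},\sigma_\bt\rangle\prod_{j=0}^JE_{f_j}(S_{\br^{j-1}/\br^j}).
\]
The sum is over the chains $\bl=\br^{-1}\supseteq\br^0\supseteq\dots\supseteq\br^J$ with $\|\br^{j-1}\|-\|\br^j\|=d(f_j)\gamma_j$. Note that $\|\br^0\|\leq2s$.

We attach to such a chain a matrix $(a_{uv})$ of non-negative real numbers. Each part $(\varphi,i)$ of $\bl$ gives $d(\varphi)$ identical rows $u$, for which we put $\ell_u=\lambda_i(\varphi)$. Each $j\in\{0,\dots,J\}$ gives $d(f_j)$ identical columns $v$, for which we put $\gamma_v=\gamma_j$. The corresponding entries are
\[
a_{uv}=\big(\rho_i^{j-1}(\varphi)-\rho_i^j(\varphi)\big)/d(f_j).
\]
Then
\[
\sum_u\ell_u=n,\qquad\sum_va_{uv}\leq\ell_u,\qquad\sum_ua_{uv}=\gamma_v,\qquad\sum_v\gamma_v^2=\Gamma .
\]
Put $\Delta_u=\ell_u^2-\sum_va_{uv}^2\geq0$. By Lemma \ref{lem:spec}, the term of the chain, divided by $E_1(S_\bl)$, has modulus at most
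\begin{equation}\label{eq:term}
q^{Cs+\frac12\sum_u\Delta_u}.
\end{equation}
Here we used part (1) of the lemma for $j=0$, part (2) for $j\geq1$, and part (3) for $\sigma_\bt$.

\emph{Step 2: the exponent.} Let $\beta_v$ be the sum of the entries of column $v$ lying in small rows. Choose $v_0$ with $\beta_{v_0}$ maximal, and put
\[
y=B-\beta_{v_0},\qquad\eta=1-\gamma_{v_0}/n\in[0,1].
\]
Assume first that $B>0$. Merge the small rows into a single row $*$, with $\ell_*=B$ and $a_{*v}=\beta_v$. Then $\Delta_*=B^2-\sum_v\beta_v^2\geq By$. For the merged matrix we have the identity
\[
\sum_u\frac{\Delta_u}{\ell_u}=n-\frac\Gamma n-\sum_{u,v}\frac1{\ell_u}\Big(a_{uv}-\frac{\gamma_v\ell_u}n\Big)^2 .
\]
We multiply it by $m$, use $\ell_u\leq m$ for the big rows, and keep only the term $(*,v_0)$ in the last sum. This gives
\[
\sum_{u\text{ big}}\Delta_u\leq\frac mn(n^2-\Gamma)-my-\frac mB(y-B\eta)^2 .
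\]
Each small row satisfies $\Delta_u\leq\ell_u^2-a_{uv_0}^2\leq\frac m2(\ell_u-a_{uv_0})$. So the small rows contribute at most $my/2$ in total. Distinguishing whether $y\geq B\eta/2$, we also see that $y/4+(y-B\eta)^2/B\geq B\eta^2/8$. For the original matrix we thus obtain
\begin{equation}\label{eq:CS}
\sum_u\Delta_u\leq\frac mn(n^2-\Gamma)-\frac{my}4-\frac{mB\eta^2}8 .
\end{equation}
If $B=0$, then $y=0$ and (\ref{eq:CS}) follows from the identity without any merging.

If $\eta\geq s/(2n)$, we insert the bound $\Gamma\geq N(\bmu)-2sn/m$ in (\ref{eq:CS}). If $\eta<s/(2n)$, we use instead
\[
\Gamma\geq\gamma_{v_0}^2\geq(n-s/2)^2\geq N(\bmu)+s^2/4,
\]
which follows from (\ref{eq:D}). In both cases
\begin{equation}\label{eq:exp}
\frac12\sum_u\Delta_u\leq\frac{mD}{2n}+s-\frac{mBs^2}{64n^2}-\frac{my}8 .
\end{equation}

\emph{Step 3: the number of chains.} By (\ref{eq:term}) and (\ref{eq:exp}), the bound (\ref{eq:goal}) will follow from
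\begin{equation}\label{eq:chains}
\sum_{\text{chains}}q^{-my/8}\leq q^{Cs}.
\end{equation}
Let $j_0$ be the step to which the column $v_0$ belongs. A chain is determined by the following data.
\begin{enumerate}
\item The index $j_0$ and the multipartitions $\br^0$ and $\br^{j_0}$. Since $J\leq2s$ and both have size at most $2s$, there are at most $q^{Cs}$ choices.
\item The amounts removed from the big parts at the steps $1,\dots,J$. There are at most $4n/m$ big parts. So these are at most $8s$ non-negative integers with sum at most $2s$, and there are at most $2^{10s}$ choices.
\item The non-zero amounts removed from the small parts at the steps $j\geq1$ with $j\neq j_0$. We record each such removal as a pair $(\varphi,k)$, where $k$ is the amount. We colour the pair by $j$ and by the length of the part just before the removal. The multiset of coloured pairs suffices, because $\rho^j(\varphi)$ must again be a partition.
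\end{enumerate}
In the third item there are at most $Jm\leq2m^2$ colours, and the total weight $y'$ is at most $\min(y,2s)$. By Remark \ref{rem:count}, the sum in (\ref{eq:chains}) is at most
\[
q^{Cs}\sum_{y'=0}^{2s}\big(8m^2q\cdot q^{-m/8}\big)^{y'} .
\]
Since $m^22^{-m/8}$ is bounded, this proves (\ref{eq:chains}).
\end{proof}

\subsection{Characters with a dominant part}

The loss $q^{Cs}$ in Proposition \ref{prop:main} is too large for Theorem \ref{thm:bound} when $r$ is much smaller than $n$. The next two results deal with that range.

\begin{prop}\label{prop:gap}
Suppose that $m=\lambda_1(\varphi_0)$ with $d(\varphi_0)=1$, and that all other parts of $\bl$ are at most $m-w$, where $w\leq m$. If $1\leq s=s(g)\leq w/4$, there is a root of unity $\zeta$ such that
\[
\left|\frac{\chi(g)}{\chi(1)}-\zeta\,t^{rs}\right|\leq q^{-\frac{rD}{2n}+Cs-\frac w2}.
\]
If $\chi$ is unipotent, we can take $\zeta=1$.
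\end{prop}

\begin{proof}
We may assume that $g=g_\bmu$ with $\bmu$ normalized. Let $\bar\bmu$ be obtained by deleting the part $\mu_1(1)=n-s$. It has size $s$, and
\begin{equation}\label{eq:Dbar}
D=2ns-s^2-N(\bar\bmu).
\end{equation}
By (\ref{eq:pieri}) and (\ref{eq:b}),
\[
Q_\bmu=(t;t)_{\mu_1(1)-\mu_2(1)}\;e_{n-s}(X_1)\,Q_{\bar\bmu}+\sum_\bk c_\bk Q_\bk,\qquad\sum_\bk|c_\bk|\leq C^s .
\]
Each $\bk$ arises from $\bmu$ by moving $j\geq1$ cells from the later parts of $\mu(1)$ to its first part. Hence $N(\bk)\geq N(\bmu)+2j(n-2s)\geq N(\bmu)+n$. We apply Proposition \ref{prop:main} and (\ref{eq:ratio}) to the elements $g_\bk$. This shows that the sum over $\bk$ contributes at most
\[
q^{Cs-\frac D2+\frac{m(D-n)}{2n}}=q^{-\frac{rD}{2n}+Cs-\frac m2}
\]
to the right-hand side of (\ref{eq:ratio}) for $g$.

By (\ref{eq:cop}), the first term contributes $\big(1+O(q^{2s-n})\big)\sum_{\|\br\|=s}T_\br$, where
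\[
T_\br=t^{D/2}\,\frac{E_1(S_{\bl/\br})}{E_1(S_\bl)}\,\langle S_\br,Q_{\bar\bmu}\rangle .
\]
Put $y=s-\rho_1(\varphi_0)$.

If $y=0$, then $\chi^\br$ is linear, so $\langle S_\br,Q_{\bar\bmu}\rangle=\zeta\,t^{(N(\bar\bmu)-s)/2}$ for a root of unity $\zeta$. If $\varphi_0$ is trivial, then $\zeta$ does not depend on $\bar\bmu$, and evaluation at the identity gives $\zeta=1$. Lemma \ref{lem:naruse} and (\ref{eq:Dbar}) now give $T_\br=\zeta t^{rs}H$ with $|H-1|\leq q^{Cs-w}$.

If $y\geq1$, we have $\sum_{\varphi,i}d(\varphi)\lambda_i(\varphi)\rho_i(\varphi)\leq ms-wy$. By Lemma \ref{lem:spec}(1), the middle factor of $T_\br$ has modulus at most $q^{Cs+ms-wy-N(\br)/2}$. From $|\chi^\br(g_{\bar\bmu})|\leq\chi^\br(1)$ and (\ref{eq:deg}), the last factor has modulus at most $q^{Cs+(s^2-N(\br)-N(\bar\bmu))/2}$. Since $N(\br)\geq(s-y)^2$, we get
\[
|T_\br|\leq q^{Cs-rs-wy+s^2-N(\br)}\leq q^{Cs-rs-y(w-2s)}\leq q^{Cs-rs-w}.
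\]
There are at most $q^{Cs}$ multipartitions $\br$, and $rs\geq rD/(2n)$. The proposition follows.
\end{proof}

\begin{lemma}\label{lem:bounded}
For every $r_0$ there is $K$ such that $|\chi(g)|/\chi(1)\leq(nq)^Kq^{-rs}$ whenever $r\leq r_0<n/2$.
\end{lemma}

\begin{proof}
In this proof $K$ denotes constants depending only on $r_0$. The largest part of $\bl$ belongs to an orbit $\varphi_0$ of size one. Expanding the Jacobi--Trudi determinant for $\varphi_0$ along its first row gives $S_\bl=\sum_{u=0}^re_{n-u}(Y_{\varphi_0})A_u$, with $A_u$ of degree $u$. By (\ref{eq:Y}), $A_u$ is a combination of monomials in the $e_k(X_f)$, with coefficients whose moduli have sum at most $q^K$.

The function $e_{n-u}(Y_{\varphi_0})$ corresponds to a linear character. So its coefficient on $P_\bk$ has modulus $q^{-(N(\bk)-n+u)/2}$. Now multiply by one of the monomials and extract the coefficient of $P_\bmu$ using (\ref{eq:pieri}). Only multipartitions $\bk\subseteq\bmu$ contribute, and the Pieri coefficients involved have total modulus at most $(Cn)^u$. For these $\bk$ we have $N(\bk)\geq N(\bmu)-2u(n-s)$. Theorem \ref{thm:green} therefore gives $|\chi(g)|\leq(nq)^Kq^{r(n-s)}$. On the other hand, $\chi(1)\geq q^{rn-K}$ by (\ref{eq:deg}) and the remark following it.
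\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}

We may assume that $r,s\geq1$. Since $D\leq2ns$, the statement is trivial for $n\leq C/2$. So we may also assume that $n$ exceeds any given absolute constant. Let $C_1\geq1$ be a constant valid in both Propositions \ref{prop:main} and \ref{prop:gap}.

If $r\geq n/5$, then $C_1s\leq10C_1rs/(2n)$, and Proposition \ref{prop:main} suffices.

Suppose now that $r<n/5$. The largest part then belongs to an orbit of size one, and every other part is at most $r\leq m/4$. Thus $B=r$, and Proposition \ref{prop:gap} applies with $w=m-r\geq3n/5$. Put $c=1/(10C_1)$. There are three cases.

If $s\leq cn$, Proposition \ref{prop:gap} bounds the ratio by $q^{-rD/(2n)}(1+q^{-n/5})$. For large $n$ we have $1+q^{-n/5}\leq q^{1/n}\leq q^{rs/n}$.

If $s>cn$ and $r\geq80C_1/c$, then $mBs^2/(64n^2)\geq rcs/80\geq C_1s$. Proposition \ref{prop:main} bounds the ratio by $q^{-rD/(2n)}$.

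If $s>cn$ and $r<80C_1/c$, we use Lemma \ref{lem:bounded}. By (\ref{eq:D}),
\[
rs-\frac{rD}{2n}\geq\frac{s^2}{2n}\geq\frac{c^2n}2,
\]
and $q^{c^2n/2}\geq(nq)^K$ for large $n$, uniformly in $q$.\qed

\section{Tensor products of characters}

\subsection{Main result}\label{ss:main}

By (\ref{eq:frob}), Theorem \ref{thm:main} is a consequence of the following estimate.

\begin{prop}\label{prop:sum}
Let $\chi_1,\dots,\chi_k$ be irreducible characters of $G$ with $\sum_ir(\chi_i)=2n+\delta$. If $n\geq C$ and $\delta\geq C$, then
\[
\sum_{g\in G\setminus Z}\ \prod_{i=1}^k\frac{|\chi_i(g)|}{\chi_i(1)}\leq q^{\,C-\delta(1-C/n)} .
\]
\end{prop}

\begin{proof}
Let $s\geq1$. There are at most $q^{Cs}$ classes of support $s$. Indeed, if $s<n/2$ such a class is determined by an element of $Z$ and a multipartition of size $s$, and otherwise $n\leq2s$. By (\ref{eq:b}), each of these classes has at most $q^{D+Cs}$ elements.

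Let $C_0$ be the constant of Theorem \ref{thm:bound}. On a class of support $s$ and dimension $D$, the product of the ratios is at most
\[
q^{-D+C_0s-\delta(D-C_0s)/(2n)} .
\]
We use $D\geq2s(n-s)$ for $s\leq2$, and $D\geq ns$ for $s\geq3$. For $n\geq C_0+4$ this gives
\[
\frac{D-C_0s}{2n}\geq\Big(1-\frac{C_0+4}n\Big)\frac{s+3}4 .
\]
Put $\delta'=\delta\,(1-(C_0+4)/n)$. The whole sum is at most $\sum_{s\geq1}q^{C_2s-\delta'(s+3)/4}$ for an absolute constant $C_2$. If $n$ and $\delta$ are large enough, then $\delta'\geq4(C_2+1)$, and this series is at most $2q^{C_2-\delta'}$.
\end{proof}

\subsubsection{Non-vanishing of multiplicities}

Complex conjugation preserves the rank. Applying Theorem \ref{thm:main} to $(\chi_1,\dots,\chi_k,\overline\psi)$ gives the following criterion.

\begin{cor}\label{cor:nonvan}
There is an absolute constant $C$ such that, if $n\geq C$ and
\[
r(\chi_1)+\dots+r(\chi_k)+r(\psi)\geq2n+C,
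\]
then the irreducible character $\psi$ occurs in $\chi_1\otimes\cdots\otimes\chi_k$ if and only if its central character is the product of those of the $\chi_i$.
\end{cor}

\subsubsection{Convergence to Plancherel measure}

Let $\theta=\chi_1\otimes\cdots\otimes\chi_k$, and let $\omega$ be its central character. On the set of irreducible characters $\psi$ lying over $\omega$, consider the probability measures
\[
p(\psi)=\frac{\langle\theta,\psi\rangle\,\psi(1)}{\theta(1)},\qquad\pi(\psi)=\frac{\psi(1)^2}{|G/Z|} .
\]

\begin{cor}\label{cor:cutoff}
There is an absolute constant $C$ such that the following holds for $n,\delta\geq C$.

\noindent(1) If $\sum_ir(\chi_i)=n+\delta$, then $\|p-\pi\|_{\mathrm{TV}}\leq q^{\,C-\delta(1-C/n)}$.

\noindent(2) If $\sum_ir(\chi_i)=n-\delta$ and every $r(\chi_i)$ is less than $n/2$, then $\|p-\pi\|_{\mathrm{TV}}\geq1-q^{\,C-\delta^2}$.
\end{cor}

\begin{proof}
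(1) By the Cauchy--Schwarz inequality and orthogonality,
\[
4\|p-\pi\|_{\mathrm{TV}}^2\leq\sum_\psi\frac{p(\psi)^2}{\pi(\psi)}-1=\sum_{1\neq g\in G/Z}\frac{|\theta(g)|^2}{\theta(1)^2} .
\]
Apply Proposition \ref{prop:sum} with each $\chi_i$ taken twice.

(2) The level of $\psi$ is the least $j$ such that a twist of $\psi$ by a linear character occurs in the $j$-th power of the Weil character $g\mapsto\epsilon^n(\epsilon q)^{\dim\ker(g-1)}$. By \cite[\S\S3--4]{GLT}, the level of $\chi^\bl$ is $n-\max_{d(\varphi)=1}\lambda_1(\varphi)$. So each $\chi_i$ has level $r(\chi_i)$, and every constituent $\chi^\bl$ of $\theta$ has $\lambda_1(\varphi)\geq\delta$ for some $\varphi$ of size one.

Fix such an orbit $\varphi$ and an integer $a\geq\delta$. If $\lambda_1(\varphi)=a$, let $\bar\bl$ be obtained by deleting this part. By (\ref{eq:deg}) and the remark following it, $\chi^\bl(1)\leq Cq^{a(n-a)}\chi^{\bar\bl}(1)$. The squared degrees of these characters therefore have sum at most
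\[
Cq^{2a(n-a)}|G_{n-a}|\leq Cq^{-a^2}|G_n| .
\]
Summing over $\varphi$ and $a$, we see that the support of $p$ has $\pi$-measure at most $q^{C-\delta^2}$.
\end{proof}

If all the $\chi_i$ are equal to $\chi$, then $p$ is the law after $k$ steps of the tensor product Markov chain of \cite{Fu}, started at the trivial character. So for every $\chi$ with $1\leq r(\chi)=o(n)$, this chain has cutoff at time $n/r(\chi)$ with a bounded window. The limit measure is Plancherel measure conditioned on the central character.

\subsection{Computations in the critical window}

\begin{proof}[Proof of Theorem \ref{thm:window}]
Let $\mathcal M_s$ be the contribution to (\ref{eq:frob}) of the elements of support $s$, so that $\mathcal M_0=1$. Write $r_i=r(\chi_i)$.

We first bound $\mathcal M_s$ independently of $n$. For large $n$, some $r_i$ is at least $n/k$. For this character we have $B=r_i$ and $m\geq cn$. We apply Proposition \ref{prop:main} to all the characters, and count classes as in the proof of Proposition \ref{prop:sum}. Since $D\leq2ns$, we get
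\[
|\mathcal M_s|\leq q^{Cks+|\delta|s-cs^2/(64k)} .
\]
This is summable in $s$, so we may pass to the limit term by term.

Fix $s\geq1$ and let $n\to\infty$. The elements of $G/Z$ of support $s$ correspond bijectively to the elements $g\in G$ with $\dim\ker(g-1)=n-s$. Their classes are indexed by the multipartitions $\bar\bmu$ of size $s$. By (\ref{eq:Dbar}), the class indexed by $\bar\bmu$ has size
\[
q^D\,\frac{(t;t)_n}{b_\bmu}=(1+o(1))\,\frac{q^{2ns-s^2}}{q^{N(\bar\bmu)}b_{\bar\bmu}} .
\]
The last denominator is the order of a centralizer in $G_s$, and the reciprocals of these orders have sum $1$. So there are $(1+o(1))q^{2ns-s^2}$ such elements.

Proposition \ref{prop:gap} applies to each $\chi_i$ with $w\geq3cn/4$. Moreover $r_is-r_iD/(2n)\leq s^2$ by (\ref{eq:D}). Hence $\chi_i(g)/\chi_i(1)=(1+o(1))\,t^{r_is}$ for all these elements, and
\[
\mathcal M_s=(1+o(1))\,q^{2ns-s^2}\,t^{(2n+\delta)s}\longrightarrow q^{-s^2}(\epsilon q)^{-\delta s}.\qedhere
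\]
\end{proof}

\begin{example}
Take three unipotent characters of $\GL_n(\F_q)$ with hook partitions $(m_i,1^{n-m_i})$, where $m_i\sim n/3$ and $m_1+m_2+m_3=n-\delta$. Then
\[
\mathcal M\longrightarrow1+q^{-\delta-1}+q^{-2\delta-4}+\cdots .
\]
So no fixed $\delta$ forces $\mathcal M\to1$ when $q$ is fixed, and the error term of Theorem \ref{thm:main} is attained up to the factor $q^{C+1}$.
\end{example}

\end{document}
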